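\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ran}{ran}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\begin{document}

\title{Point spectrum for Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization for the adjacency operator of supercritical Galton--Watson trees: at all energies when the tree is close to critical, and at large energies for any finite mean offspring number. In particular, for the Bethe lattice and for the local limit of the Erd\H os--R\'enyi graph, the quantum percolation threshold lies strictly above the classical one.
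\end{abstract}

\maketitle

\section{Introduction and main results}

Our subject is quantum percolation on trees. A basic question about this model, which goes back to de Gennes, Lafore and Millot \cite{GLM}, is whether a quantum particle can escape through a random cluster as soon as the cluster is infinite. We show that on a tree it cannot.

Let $T$ be a Galton--Watson tree with root $O$ and offspring distribution $\{p_j\}_{j\ge0}$ of mean $d<\infty$. The root may have an offspring distribution of its own, also of finite mean. Write $|y|$ for the distance from $O$ to $y$. The adjacency operator
\[
(A\psi)(x)=\sum_{y\sim x}\psi(y)
\]
is almost surely essentially self-adjoint on the finitely supported functions. We call $A$ \emph{localized} in an open set $I\subset\R$ if
\begin{enumerate}
\item almost surely its spectrum in $I$ is pure point, and the range of $\chi_I(A)$ is spanned by exponentially decaying eigenfunctions;
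\item there are $C,\gamma>0$ such that, for all $n$,
\[
\E\,\sup_{t\in\R}\big\|\chi_{\{|y|\ge n\}}\,e^{-itA}\chi_I(A)\delta_O\big\|\le Ce^{-\gamma n}.
\]
\end{enumerate}

Our first result is

\begin{theorem}\label{critical}
For every $k\ge2$ and $c>0$ there is an $\varepsilon>0$ such that, if $p_k\ge c$ and $d\le1+\varepsilon$, then $A$ is localized in $\R$.
\end{theorem}

There are two standard examples. The Poisson tree of mean $d$ is the local limit of the Erd\H os--R\'enyi graph $G(N,d/N)$. The open cluster of bond percolation with parameter $p$ on the $(b+1)$-regular tree, $b\ge2$, has binomial offspring and $d=bp$. Both are infinite with positive probability exactly when $d>1$, and both have $p_2\ge1/20$ for $1\le d\le1.1$. This gives

\begin{corollary}\label{threshold}
There is an absolute constant $\varepsilon>0$ such that, in both examples, $A$ is localized in $\R$ whenever $1<d\le1+\varepsilon$.
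\end{corollary}

Absolutely continuous spectrum does occur, with positive probability, if $p$ is close to one (Bordenave \cite{Bo}) and if the Poisson mean is large (Arras and Bordenave \cite{AB}); see also \cite{Ke}. Thus both models have a spectral transition, and it takes place strictly after the appearance of infinite clusters. This was predicted by Harris \cite{Ha}, whose value for the Poisson threshold is $d\approx1.42$ (see also \cite{BG}).

\begin{remark*}
These trees have many finitely supported eigenfunctions, but Theorem \ref{critical} is not explained by them. Their eigenvalues are algebraic, whereas the expected spectral measure of the Poisson tree has a continuous part for every $d>1$ \cite{BSV}. Hence Corollary \ref{threshold} produces eigenfunctions of infinite support.
\end{remark*}

Far from criticality, localization persists in the tails of the spectrum.

\begin{theorem}\label{tails}
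Assume that $1<d<\infty$ and that $\{p_j\}$ is not concentrated at one point. Then there is an $E_0$ such that $A$ is localized in $\{|E|>E_0\}$.
\end{theorem}

The interesting case is that of unbounded offspring, where $A$ is almost surely unbounded if $T$ is infinite. Together with \cite{AB}, Theorem \ref{tails} shows that on the Poisson tree of large mean a localized energy range coexists with absolutely continuous spectrum. We do not locate either transition, and we make no claim about percolation on $\mathbb Z^n$ or about the eigenvectors of the finite graph $G(N,d/N)$.

The proofs resemble the mechanism by which Breuer and Frank \cite{BF} exclude absolutely continuous spectrum on radial trees. It has two steps. By Remling's Theorem \cite{Re}, such spectrum forces the left and right m-functions of a one-dimensional limit operator to match. By a Borg--Marchenko argument, the m-function determines the next piece of the tree. The past of the tree then predicts its future, which is impossible if the tree is irregular.

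Our trees have no symmetry, and Remling's Theorem does not see singular continuous spectrum, so neither step applies directly. We regard the path between two distant vertices as a one-dimensional operator, with the rest of the tree acting as point interactions. Suppose an eigenfunction has weight at least $1/M$ at both ends. Proposition \ref{remling} sorts such eigenfunctions into $O(M^3)$ classes, \emph{whatever the size of the tree}, so that within a class the direction of the eigenfunction along any edge can be predicted from either side of that edge. Two quantitative uniqueness statements then show that this direction betrays the neighboring subtrees. Since these are independent, such predictions succeed with exponentially small probability.

The usual methods meet two obstacles here. The disorder is discrete, so the fractional moment method \cite{AM}, used on trees in \cite{AM,Br}, is not available. Moreover, the density of states has atoms at the eigenvalues of finite trees \cite{Sa}, so the Wegner estimates behind one-dimensional Bernoulli localization \cite{CKM} fail. (For Bernoulli potentials on lattices see \cite{LLZ}.) The closest localization results that we know concern random \emph{radial} trees \cite{DFS}, Erd\H os--R\'enyi graphs of diverging degree \cite{ADK}, and the extreme eigenvectors of $G(N,d/N)$, whose eigenvalues diverge with $N$ \cite{HM}. The single energy $0$ is analyzed in \cite{CS}. As far as we know, in the two examples above even the absence of absolutely continuous spectrum had not been proved for any $d>1$.

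Several other devices are borrowed. The exclusion of double resonances is classical \cite{DK}, and the counting in Lemma \ref{criterion} is modeled on \cite{DJLS}. The three words in Proposition \ref{unique} play the role of the Schottky sets with which Gou\"ezel \cite{Go} avoids moment conditions for random walks.

In Section 2 we deduce the theorems from two one-dimensional estimates. Section 3 contains the uniqueness statements, and Section 4 proves the estimates.

\section{Reduction to one-dimensional chains}

We begin with self-adjointness, following \cite{BLS}. Choose $B$ with $\sum_{j>B}jp_j<1$. Let $\Lambda_n$ consist of the generations $0,\dots,n$ and, recursively, of the children of every vertex of $\Lambda_n$ that has more than $B$ children. Almost surely every $\Lambda_n$ is finite. If $\psi\in\ell^2(T)$ solves $A\psi=i\psi$, then summing $\im\overline\psi A\psi$ over $\Lambda_n$ gives
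\[
\sum_{v\in\Lambda_n}|\psi(v)|^2\le\sqrt B\sum_{|v|\ge n}|\psi(v)|^2.
\]
Hence $\psi=0$.

\subsection{Chains}

Consider a finite tree with a marked vertex $x$, and the operator
\[
H=A+\lambda\langle\delta_x,\cdot\rangle\delta_x ,
\]
where $\lambda$ is a fixed real transcendental number. Whenever $\chi_{\{E\}}(H)\delta_x\ne0$, let $\psi_E$ be this vector, normalized. The $\psi_E$ are real and orthonormal, and $\delta_x=\sum_E\psi_E(x)\psi_E$.

The only purpose of $\lambda$ is to make these $E$ transcendental. Indeed, $(A-E)\psi_E=-\lambda\psi_E(x)\delta_x$. If $E$ were algebraic, $(A-E)\varphi=\delta_x$ would therefore have a solution with algebraic entries, and pairing with $\psi_E$ would give $\varphi(x)=-1/\lambda$.

\begin{definition}
Let $M\ge1$. The vertices $x$ and $y$ are \emph{$M$-resonant in $I$} if $\psi_E(x)^2\ge1/M$ and $\psi_E(y)^2\ge1/M$ for some $E\in I$.
\end{definition}

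A \emph{chain} is a tree made of a path $v_0,\dots,v_n$, $n\ge1$, and of disjoint finite trees $D_j$ rooted at $v_j$, with marked vertices $x\in D_0$ and $y\in D_n$. We call the $D_j$ \emph{decorations}.

Let $D$ be the random tree whose root has $j$ children with probability $(j+1)p_{j+1}/d$, and whose other vertices reproduce according to $\{p_j\}$. Chains arise through the following standard formula.

\begin{proposition}[\cite{LPP}]\label{spine}
Suppose that the root of $T$ also has offspring distribution $\{p_j\}$. For any function $X\ge0$ of a rooted tree with a marked vertex,
\[
\E\sum_{|y|=n}X(T,y)=d^n\,\E X(\hat T,v_n).
\]
Here $\hat T$ is a path $v_0,\dots,v_n$ with copies of $D$ at $v_0,\dots,v_{n-1}$ and a copy of $T$ at $v_n$, all independent.
\end{proposition}

Given $k\ge2$, let $F_0$ be a root with $k-1$ childless children. Let $F_1$ be obtained from $F_0$ by giving $k$ childless children to one of them. In the next two theorems $D_0$, $D_n$, $x$, $y$ and $\lambda$ are arbitrary and deterministic. The constants do not depend on them, nor on $n$ or $M$.

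\begin{theorem}\label{critical1d}
Given $k\ge2$ and $c'>0$, there are $C,\gamma>0$ with the following property. If $D_1,\dots,D_{n-1}$ are independent and $\PP(D_j=F_l)\ge c'$ for all $j$ and $l=0,1$, then
\[
\PP(x\text{ and }y\text{ are $M$-resonant in }\R)\le CM^3e^{-\gamma n}.
\]
\end{theorem}

For $d>1$, let $q$ be the extinction probability and put
\[
d_*:=d\,\PP(D\text{ is finite})=\sum_{j\ge1}jp_jq^{j-1}.
\]
Strict convexity of the generating function gives $d_*<1$.

\begin{theorem}\label{tails1d}
Let $\{p_j\}$ be as in Theorem \ref{tails}, and let $a>d_*$ and $\sigma,\vartheta>0$ with $e^\sigma a<1$. There are constants $\nu,E_0,C$ and a property of rooted trees, called being \emph{rich}, such that the following holds.
\begin{enumerate}
\item Being rich depends only on the first $2\nu$ generations, and $d\,\PP(D\text{ is not rich})\le a$.
\item Let $D_1,\dots,D_{n-1}$ be independent copies of $D$, cut off at any given depths greater than $2\nu$. Condition on which of them are rich, and let $\tau$ be the number of rich ones. Then
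\[
\PP(x\text{ and }y\text{ are $M$-resonant in }\{|E|>E_0\})\le CM^3e^{2\sigma n}\vartheta^\tau .
\]
\end{enumerate}
\end{theorem}

\subsection{From chains to trees}

Fix a vertex $x$ in the usual labeling of $T$ by finite sequences of integers. Expectations in this subsection are taken over the event $x\in T$, and constants may depend on $x$.

For $R>|x|$ let $T_R$ be $T$ cut off at depth $R$, and let $H_R$ be the operator $H$ on $T_R$ with $\lambda=\pi/R$, extended by zero. Then $H_R\to A$ on a core, hence in the strong resolvent sense. For $\Lambda\subset T$ put
\[
Q(\Lambda)=\sup\{\|\chi_\Lambda f(A)\delta_x\|:\ f\in C_c(I),\ |f|\le1\}.
\]
It suffices to prove, for every $x$, that
\begin{equation}\label{goal}
\E\,Q(\{|y|\ge n\})\le Ce^{-\gamma' n}\quad\text{for some }\gamma'>0.
\end{equation}
Indeed, by bounded pointwise limits, $Q$ also controls $f(E)=e^{-itE}\chi_I(E)$ and $f=\chi_{\{E\}}$, $E\in I$. The first choice gives (2). It also shows that the orbit of $\chi_I(A)\delta_x$ under $e^{-itA}$ is almost surely precompact, so that this vector lies in the pure point subspace. The second choice and Borel--Cantelli show that the vectors $\chi_{\{E\}}(A)\delta_x$ decay exponentially.

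\begin{lemma}\label{criterion}
Let $K>1$ and let $\tau:T\to\{0,1,\dots\}$ be a random function. Assume that, for all $u\ge0$ and $R>|x|$,
\begin{gather}
\E\,\#\{y:\tau(y)\le u\}\le CK^u,\label{volume}\\
\E\,\#\{y\in T_R:\tau(y)=u,\ x,y\text{ are $K^{8u}$-resonant in }I\}\le CK^{-u},\label{few}
\end{gather}
where resonance refers to $H_R$. Then $\E\,Q(\{\tau\ge u\})\le C'K^{-u}$.
\end{lemma}

\begin{proof}
Fix $R$ and a large $u$. Outside an event of probability $O(K^{-u})$, for every $w\ge u$ we have $\#\{\tau\le w\}\le K^{2w}$, and the set in \eqref{few}, with $w$ for $u$, is empty. Let
\[
\mathcal E_w=\{E\in I:\psi_E(x)^2\ge K^{-8w}\}.
\]
These sets increase with $w$. So for $w\ge u$ and $E\in\mathcal E_w$,
\[
\|\chi_{\{\tau\ge w\}}\psi_E\|^2\le\sum_{w'\ge w}K^{2w'}K^{-8w'}=O(K^{-6w}),
\]
which is at most $1/2$ for large $u$. Bessel's inequality then gives $\#\mathcal E_w\le2K^{2w}$.

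Now split $f(H_R)\delta_x=\sum_Ef(E)\psi_E(x)\psi_E$ into two parts. The terms with $E\in\mathcal E_u$ have total norm $O(K^{2u}K^{-3u})$ on $\{\tau\ge u\}$. The sum of the others has squared norm at most $\sum_{w>u}2K^{2w}K^{-8(w-1)}=O(K^{-6u})$. This proves the claim for $H_R$, uniformly in $R$. Since $Q$ is lower semicontinuous under strong resolvent convergence, Fatou's lemma finishes the proof.
\end{proof}

Put $n_x=\max(|x|,1)$ and fix an integer $n_1\ge1$. Let $|y|=n_x+n+n_1$ with $n\ge1$, and let $v_j$ be the ancestor of $y$ in generation $n_x+j$. For $R\ge|y|$ this makes $T_R$ a chain. Apply Proposition \ref{spine} to the subtrees rooted in generation $n_x$. An expected sum over all such $y$ then becomes at most $Cd^n$ times an expectation in which $D_1,\dots,D_{n-1}$ are copies of $D$, cut off at depths greater than $n_1$, and independent of each other and of $D_0,D_n$.

\begin{proof}[Proof of Theorem \ref{critical}]
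Let $\varepsilon\le c/2$. From $d-1\ge p_k-p_0$ we get $p_0\ge c/2$, and hence $\PP(D=F_l)\ge c':=(c/2)^{2k}$. Take $\gamma$ from Theorem \ref{critical1d}, put $K=e^{\gamma/26}$, and require $1+\varepsilon\le K$. Let $n_1=1$ and $\tau(y)=|y|$. Then \eqref{volume} holds, and the left side of \eqref{few} is at most $Cd^uK^{24u}e^{-\gamma u}\le CK^{-u}$. Lemma \ref{criterion} gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tails}]
Choose $a>d_*$, $\sigma>0$ and $K>1$ with $e^{2\sigma}(a+d/K)<1$. Apply Theorem \ref{tails1d} with $\vartheta=K^{-26}$, and take $n_1=2\nu$. Let $\tau(y)$ be the number of rich trees among $D_1,\dots,D_{n-1}$, with $\tau(y)=0$ if $|y|\le n_x+n_1$. This does not depend on $R$, and
\begin{equation}\label{gen}
\E\sum_ye^{2\sigma|y|}K^{-\tau(y)}\le C\sum_{n\ge0}\big(e^{2\sigma}(a+d/K)\big)^n<\infty .
\end{equation}
This implies \eqref{volume}. It also bounds the left side of \eqref{few} by $CK^{24u}\vartheta^uK^u=CK^{-u}$. Finally, by \eqref{gen}, the inclusion $\{|y|\ge n\}\subset\{\tau\ge u\}$ fails with probability at most $CK^ue^{-2\sigma n}$. Lemma \ref{criterion} with $u=\lfloor\sigma n/\log K\rfloor$ gives \eqref{goal}.
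\end{proof}

\section{The m-function and uniqueness}

\subsection{Green's formula and the m-function}

Deleting the edge $v_jv_{j+1}$ splits a chain into halves $T_j^-\ni x$ and $T_j^+\ni y$. For an eigenfunction $\psi$ put $\Psi_j=(\psi(v_j),\psi(v_{j+1}))$, $0\le j<n$, and write $\wedge$ for the determinant of two vectors in $\R^2$.

Suppose two chains share a half $\Lambda=T_j^-$ or $\Lambda=T_j^+$, and let $\psi,\psi'$ be real eigenfunctions on them with eigenvalues $E,E'$. Summation over $\Lambda$ gives
\begin{equation}\label{green}
|E-E'|\,|\langle\psi,\psi'\rangle_{\ell^2(\Lambda)}|=|\Psi_j\wedge\Psi_j'| .
\end{equation}
We also note that for $\psi=\psi_E$,
\begin{equation}\label{nonzero}
\psi(y)\ne0\quad\Longrightarrow\quad\Psi_j\ne0\ \text{ for all }j.
\end{equation}
For if $\Psi_j=0$, then $\chi_{T_j^+}\psi$ lies in $\ker(H-E)$ and vanishes at $x$. It is therefore orthogonal to $\psi_E$, hence zero.

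The m-function of a finite rooted tree is the diagonal entry of its resolvent at the root, for $z\in\C^+$. Let $S$ be the sum of the m-functions of the subtrees rooted at the children of the root. Then $m=-1/(z+S)$, by the Schur complement formula.

In a chain, let $S_j$ be this sum for $D_j$. Let $m_j^-$ and $m_j^+$ be the m-functions at $v_j$ of the restrictions of $H$ to $T_j^-$ and $T_{j-1}^+$, and let $G_j=\langle\delta_{v_j},(H-z)^{-1}\delta_{v_j}\rangle$. For $0<j<n$,
\begin{equation}\label{rec}
m_j^\pm=\frac{-1}{z+S_j+m_{j\pm1}^\pm},\qquad
G_j=\frac{-1}{z+S_j+m_{j-1}^-+m_{j+1}^+}.
\end{equation}

\subsection{Uniqueness for two decorations}

Let $\mathcal P=\{0,\pm\sqrt k\}$. If $D_j=F_l$, $0<j<n$, and $E\notin\mathcal P$, then eliminating the decoration from the eigenvalue equation gives
\[
\psi(v_{j-1})+\psi(v_{j+1})=h_l(E)\psi(v_j),
\]
where
\[
h_0(E)=E-\frac{k-1}E,\qquad h_1(E)=E-\frac{k-2}E-\frac E{E^2-k}.
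\]
Equivalently, $\Psi_j=Y_l\Psi_{j-1}$ with $Y_l=\left(\begin{smallmatrix}0&1\\-1&h_l\end{smallmatrix}\right)$. The transfer matrix of a word in the letters $0,1$ is the corresponding product. Note that $h_0-h_1=k/(E(E^2-k))$ never vanishes.

\begin{lemma}\label{three}
Fix $E\notin\mathcal P$ and a line in $\R^2$. Its images under the transfer matrices of the words of length three include three distinct lines. The same is true of its preimages.
\end{lemma}

\begin{proof}
The matrix $Y_l$ acts on slopes by $t\mapsto h_l-1/t$. A slope $t\ne0$ has two distinct finite images, and $0$ is sent to $\infty$. So at most two steps produce two distinct finite slopes $t,t'$. The next step produces at least three slopes. If one of $t,t'$ is zero, we get $\infty$ and two finite ones. Otherwise we get $\{h_0,h_1\}-\{1/t,1/t'\}$, which has at least three elements. Further steps are bijective. For preimages, note that exchanging the coordinates conjugates $Y_l$ to $Y_l^{-1}$.
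\end{proof}

Given words $w_1,w_2,w_3\in\{0,1\}^L$ and a set $J\subset\R\setminus\mathcal P$, a \emph{solution} is a triple $(i,E,\varphi)$. Here $E\in J$, and $\varphi=(\varphi_0,\dots,\varphi_{L+1})$ is a nonzero real sequence such that the vectors $\Phi_j=(\varphi_j,\varphi_{j+1})$ have norm at most one and
\[
\Phi_j=Y_{w_i(j)}(E)\Phi_{j-1},\qquad1\le j\le L.
\]
Put $\rho=\min_{0\le j\le L}|\Phi_j|$. The next result says that the data at one of the two ends determine the word.

\begin{proposition}\label{unique}
The set $\R\setminus\mathcal P$ is covered by finitely many sets $J$, each with a number $\kappa\in(0,1]$ and three distinct words of equal length, for which the solutions can be labeled \emph{left} or \emph{right} so that the following holds. Let $(i,E,\varphi)$ and $(i',E',\varphi')$ be solutions with $|E-E'|\le\kappa\rho\rho'$.
\begin{enumerate}
\item If both are left and $|\Phi_0\wedge\Phi_0'|\le\kappa\rho\rho'$, then $i=i'$.
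\item If both are right and $|\Phi_L\wedge\Phi_L'|\le\kappa\rho\rho'$, then $i=i'$.
\end{enumerate}
\end{proposition}

\begin{proof}
By compactness it suffices to treat a neighborhood of each $E_*\in\R\cup\{\infty\}$, punctured if $E_*\in\mathcal P\cup\{\infty\}$.

\emph{Case 1: $E_*\in\R\setminus\mathcal P$.} The semigroup generated by $Y_0(E_*)$ and $Y_1(E_*)$ is unbounded. Otherwise its closure would be a compact group containing the nontrivial unipotent matrix $Y_1Y_0^{-1}$. So there are words whose transfer matrices $X_N$ at $E_*$ satisfy $\|X_N\|\to\infty$ and $X_N/\|X_N\|\to X$, where $X$ has rank one.

By Lemma \ref{three}, choose transfer matrices $U_i,V_i$ of words of length three so that the three lines $U_i^{-1}\ker X$ are distinct, and so are the three lines $V_i\ran X$. Put $W_i=V_iX_NU_i$. As $N\to\infty$, the closed cones
\[
\{\Phi:|W_i\Phi|\le2|\Phi|\}\qquad\text{and}\qquad\{\Phi:|W_i^{-1}\Phi|\le2|\Phi|\}
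\]
shrink to $U_i^{-1}\ker X$ and $V_i\ran X$, respectively. For the second, note that $X_N^{-1}/\|X_N\|$ tends to the adjugate of $X$, whose kernel is $\ran X$.

Fix a large $N$. There is then a $\kappa\in(0,1]$ such that $|\Phi\wedge\Phi'|>\kappa|\Phi||\Phi'|$ for nonzero vectors in different cones of the same kind. Let $w_i$ be the word of $W_i$. Call a solution left if $|\Phi_L|\le|\Phi_0|$, and right otherwise. For $E$ near $E_*$, a left solution has $\Phi_0$ in the $i$th cone of the first kind, and a right solution has $\Phi_L$ in the $i$th cone of the second kind. This gives (1) and (2).

\emph{Case 2: $E_*\in\mathcal P\cup\{\infty\}$.} Use the coordinate $\zeta=E-E_*$, or $\zeta=1/E$ if $E_*=\infty$. One of the two functions, say $h_l$, has a simple pole at $\zeta=0$. Let $\xi(\zeta)$ be the solution of $\xi+1/\xi=h_l$ that is analytic near $0$ and has a simple zero there. Put $\mathbf e=(1,\xi)$.

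Apply Lemma \ref{three} at one small real $\zeta\ne0$. It gives words $u_1,u_2,u_3$ of length three, with transfer matrices $U_i(\zeta)$, such that the vectors $\mathbf e_i=U_i^{-1}\mathbf e$ are pairwise independent at that point. The functions $\mathbf e_i\wedge\mathbf e_{i'}$, $i\ne i'$, are thus meromorphic near $0$ and not identically zero. So there is an integer $N\ge1$ such that, for small $\zeta\neq0$,
\[
|\mathbf e_i\wedge\mathbf e_{i'}|\ge|\zeta|^N,\qquad
\|U_i^{-1}\|+|\mathbf e_i|+|d\mathbf e_i/d\zeta|\le|\zeta|^{-N}.
\]
Let $w_i$ consist of $u_i$, then $4N$ letters $l$, then $u_i$ reversed. Any solution has the form
\[
\varphi_j=\alpha\,\xi^{j-3}+\tilde\alpha\,\xi^{4N+4-j},\qquad3\le j\le4N+4 .
\]
Call it left if $|\alpha|\ge|\tilde\alpha|$, and right otherwise. The words are palindromes, so it suffices to prove (1). We take $\kappa=1$.

For a left solution, $\Phi_3=\alpha(\mathbf e+O(\zeta^{4N}))$. Hence $0<|\alpha|\le2$ and
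\[
\Phi_0=\alpha\big(\mathbf e_i(\zeta)+O(|\zeta|^{3N})\big),\qquad
\rho\le|\Phi_{2N+3}|=O(|\alpha|\zeta^{2N}).
\]
Take two left solutions as in the statement, with $|\zeta'|\le|\zeta|$. Then $|\zeta-\zeta'|\le|E-E'|=O(\zeta^{4N})$, so that $\mathbf e_{i'}(\zeta')=\mathbf e_{i'}(\zeta)+O(|\zeta|^{3N})$. If $i\ne i'$, it follows that
\[
|\Phi_0\wedge\Phi_0'|\ge|\alpha\alpha'|\big(|\zeta|^N-O(\zeta^{2N})\big).
\]
For small $\zeta$ this exceeds $\rho\rho'=O(|\alpha\alpha'|\zeta^{4N})$.
\end{proof}

\subsection{Uniqueness at large energies}\label{large}

We now work under the hypotheses of Theorem \ref{tails1d}. As in the Borg--Marchenko argument of \cite{BF}, we read the tree off the asymptotics of the m-function.

Choose $\beta\in(0,1/4]$ with
\[
(4\beta)^{1/32}\le\vartheta,\qquad e^\sigma(a+d\beta^{1/3})<1 .
\]
Since $\{p_j\}$ is not concentrated at one point, there is a $B$ such that a sum of $B$ or more independent offspring numbers takes any given value with probability at most $\beta(1-1/d)/2$.

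Let $Z_i$ be the size of generation $i$. Call a tree \emph{rich} if $Z_i\ge B$ for $\nu\le i\le2\nu$. Almost surely $Z_i\to\infty$ if $D$ is infinite. We may therefore fix $\nu\ge1$ so that $d\,\PP(D\text{ is not rich})\le a$, which is part (1) of Theorem \ref{tails1d}. Put
\[
\theta=\beta^\nu,\qquad\eta=\theta\min(\sigma,1)/6 .
\]

Let $s_i$ count the walks of length $2i$ from the root that return to it for the first time at their last step. Then $s_i-Z_i$ depends only on the first $i-1$ generations. Exposing the generations $\nu+1,\dots,2\nu$ in turn, and using $\PP(D\text{ is rich})\ge1-1/d$, we find
\begin{equation}\label{anti}
\PP\big((s_1,\dots,s_{2\nu})=\mathbf s\ \big|\ D\text{ is rich}\big)\le\theta/2\qquad\text{for every }\mathbf s.
\end{equation}

Finally, let $\omega_R(z)$ be the probability that $|m(z)|\ge1$ for a Galton--Watson tree cut off at depth $R$, all of whose vertices reproduce according to $\{p_j\}$.

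\begin{lemma}\label{block}
There are $\omega_*>0$ and $E_1\ge6$ with the following property. Let $z\in\C^+$ with $|z|\ge E_1$, and assume that $\omega_{R'}(z)\le\omega_*$ for all $R'<R$. Let $\ell\ge2\nu$, and let $D^0,\dots,D^\ell$ be independent copies of $D$, cut off at depths in $(2\nu,R]$. Condition each of them to be rich or not to be rich, with $D^0$ rich, and let $S^i$ be the sum $S$ for $D^i$. Given $g_{-1}\in\C^+$, put $g_i=-1/(z+S^i+g_{i-1})$. Then
\[
\PP(|S^i|>1)\le\eta,\qquad\PP(|g_\ell|\ge1)\le\theta e^{\sigma\ell}-2\eta .
\]
\end{lemma}

\begin{proof}
Call a tree \emph{regular} if it has at most $B'$ vertices up to generation $2\nu+1$, and all subtrees rooted in that generation have $|m(z)|<1$. Taking $B'$ large and then $\omega_*$ small, we make each $D^i$ regular with probability at least $1-\eta$.

In a regular tree, for large $|z|$, the m-functions in generations $1,\dots,2\nu$ are $O(|z|^{-1})$. Deleting all later generations changes those in generation $2\nu$ by $O(|z|^{-2})$, and each step toward the root gains another factor $O(|z|^{-2})$. The Neumann series for the remaining tree now gives
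\begin{equation}\label{asymp}
S(z)=-\sum_{i=1}^{2\nu}s_iz^{1-2i}+O(|z|^{-4\nu}),
\end{equation}
uniformly over regular trees. In particular $|S|\le1$ if $E_1$ is large.

Fix regular $D^1,\dots,D^\ell$. If $|g_\ell|\ge1$, the relation $g_{i-1}=-z-S^i-1/g_i$ gives $|g_i|\ge|z|/2$ for $0\le i<\ell$. Suppose that two values $S^0$ and $\tilde S^0$ both lead to $|g_\ell|\ge1$. The corresponding values of $g_{\ell-1}$ differ by at most $2$. Running the relation backward, we get
\[
|S^0-\tilde S^0|\le2(2/|z|)^{2\ell}\le2(2/|z|)^{4\nu}.
\]
The $s_i$ of regular trees are bounded integers. So for large $E_1$, \eqref{asymp} shows that all regular $D^0$ leading to $|g_\ell|\ge1$ have the same $(s_1,\dots,s_{2\nu})$. By \eqref{anti},
\[
\PP(|g_\ell|\ge1)\le\theta/2+(\ell+1)\eta\le\theta e^{\sigma\ell}-2\eta .\qedhere
\]
\end{proof}

The hypothesis on $\omega_{R'}$ is always met at large energies.

\begin{lemma}\label{boot}
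There is an $E_0\ge E_1$ such that $\omega_R(z)\le\omega_*$ for all $R$ and all $z\in\C^+$ with $|z|\ge E_0$.
\end{lemma}

\begin{proof}
Fix $n_0$ with $\theta^{-1}\big(e^\sigma(a+d\beta^{1/3})\big)^{n_0}\le\omega_*/2$. Then take $E_0\ge E_1$ so that, with probability at least $1-\omega_*/2$, no vertex up to generation $n_0+2\nu$ has more than $E_0/2$ children. On this event, any such vertex whose subtree has $|m|\ge1$ has a child whose subtree has $|m|\ge1$. This proves the claim for $R\le n_0+2\nu$.

For larger $R$ we argue by induction. It is enough to bound by $\omega_*/2$ the expected number of paths $O=v_0,\dots,v_{n_0}$ all of whose subtrees have $|m|\ge1$. Use Proposition \ref{spine}, and condition on which of $D_0,\dots,D_{n_0-1}$ are rich.

If $\tau$ of them are, we can select at least $\tau/(2\nu+1)-1$ disjoint stretches of $2\nu+1$ consecutive vertices, each with a rich decoration at its end farthest from the root. Apply Lemma \ref{block} to these stretches, starting with the farthest. The conditional probability of the event in question is at most
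\[
\theta^{\tau/(2\nu+1)-1}e^{\sigma n_0}\le\theta^{-1}\beta^{\tau/3}e^{\sigma n_0}.
\]
Since $d^{n_0}\E\beta^{\tau/3}\le(a+d\beta^{1/3})^{n_0}$, the choice of $n_0$ completes the induction.
\end{proof}

\section{Proof of Theorems \ref{critical1d} and \ref{tails1d}}

\subsection{A Remling-type proposition}

For every chain in which $x$ and $y$ are $M$-resonant in a set $I$, choose one $E\in I$ that witnesses this. Put $\psi=\psi_E$ and
\[
r=\min_{0\le j<n}|\Psi_j| .
\]
By \eqref{nonzero}, $r>0$. We call the first index at which the minimum is attained the \emph{waist} of the chain.

\begin{proposition}\label{remling}
Let $0<\kappa\le1$. Consider a finite family of such chains that have the same waist $j_0$, and that all share $T_{j_0}^-$ or all share $T_{j_0}^+$. The family can be divided into at most $36M^3\kappa^{-2}$ classes with the following properties.
\begin{enumerate}
\item Any two members of a class satisfy $|E-E'|\le\kappa rr'$. If they share $T_j^-$ or $T_j^+$ for some $j$, then also $|\Psi_j\wedge\Psi_j'|\le\kappa rr'$.
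\item For each class there is a $z\in\C^+$ with $\re z\in I$ such that every member satisfies
\[
\max\big(|G_j(z)|,|G_{j+1}(z)|\big)\ge\frac1{4\kappa},\qquad0\le j<n .
\]
\end{enumerate}
\end{proposition}

By \eqref{rec}, part (2) is an approximate matching of the left and right m-functions along the whole chain, at a single energy. It takes the place of the reflectionless condition.

\begin{proof}
Select a member with the smallest $r$, and call its data $(E_\circ,r_\circ)$. Remove the group of all members with
\[
|E-E_\circ|\le2Mr_\circ r ,
\]
and repeat until nothing is left. Suppose that $N$ members were selected. By \eqref{green} at $j_0$, the restrictions of their eigenfunctions to the common half have pairwise inner products of modulus at most $1/(2M)$. That half contains $x$ or $y$. Add the restrictions, with signs chosen to make them positive at this vertex. We get
\[
N^2/M\le N+N^2/(2M),
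\]
so $N\le2M$.

Now subdivide the group of $(E_\circ,r_\circ)$. The members with $r\ge4Mr_\circ/\kappa$ form one class, since any two of them satisfy
\[
|E-E'|\le2Mr_\circ(r+r')\le\kappa rr' .
\]
The other members have $r\ge r_\circ$ and $|E-E_\circ|\le8M^2r_\circ^2/\kappa$. Sort them by dividing this energy range into at most $16M^2\kappa^{-2}+1$ intervals of length at most $\kappa r_\circ^2$. This gives the stated number of classes and the first inequality in (1). The second follows from \eqref{green}.

For (2), let $(E_\circ,r_\circ)$ now belong to a member of the class with the smallest $r$, and put $z=E_\circ+i\kappa r_\circ^2$. Every member has $|E-z|^2\le2\kappa^2r_\circ^2r^2$. Hence, by the spectral theorem,
\[
\im G_j(z)\ge\frac{\psi(v_j)^2\,\im z}{|E-z|^2}\ge\frac{\psi(v_j)^2}{2\kappa r^2}.
\]
It remains to recall that $\psi(v_j)^2+\psi(v_{j+1})^2\ge r^2$.
\end{proof}

\subsection{Proof of Theorem \ref{critical1d}}

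Resonant energies are transcendental, so they avoid $\mathcal P$. It therefore suffices to bound the probability of resonance in one set $J$ from Proposition \ref{unique}. Let $\kappa$ and $w_1,w_2,w_3\in\{0,1\}^L$ belong to $J$.

Choose $\lfloor(n-1)/L\rfloor$ disjoint blocks of $L$ consecutive indices in $\{1,\dots,n-1\}$. The decorations of a block spell each $w_i$ with probability at least $(c')^L$. So we may generate the blocks independently, as follows. With probability $3(c')^L$ the block is declared \emph{active} and receives one of the three words, chosen uniformly. Otherwise it is drawn from the remaining part of its distribution. Condition on the set of active blocks, say $N$ in number, and on all decorations outside them.

Fix $j_0$. One of the two halves at $j_0$ contains $N'\ge(N-1)/2$ entire active blocks. Call these blocks \emph{free}, and condition on the other active ones. The opposite half is now fixed. The remaining randomness is a uniform element $(i_1,\dots,i_{N'})$ of $\{1,2,3\}^{N'}$, listed from left to right. Apply Proposition \ref{remling} to the configurations that are resonant in $J$ with waist $j_0$, and fix one class.

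On each free block, the eigenfunction of a member is a solution in the sense of Proposition \ref{unique}, with $\rho\ge r$. Suppose that two members have the same $i_1,\dots,i_{u-1}$ and are both left on block $u$. They share the half that precedes this block. By Propositions \ref{remling}(1) and \ref{unique}(1), they have the same $i_u$.

Hence there are functions $f_u^-$, depending only on the class, such that
\[
i_u=f_u^-(i_1,\dots,i_{u-1})
\]
for every member that is left on block $u$. In the same way,
\[
i_u=f_u^+(i_{u+1},\dots,i_{N'})
\]
for every member that is right on block $u$. Extend these functions arbitrarily to all arguments.

For every member of the class, one of the two predictors $f^\pm$ is correct on at least $N'/2$ blocks. Under the uniform distribution, the number of correct guesses of either predictor is binomial with parameters $N'$ and $1/3$. So the class has probability at most
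\[
2\cdot2^{-N'/2}(4/3)^{N'}=2(8/9)^{N'/2}.
\]
Summing over the classes and over $j_0$, we bound the probability of resonance in $J$ by
\[
72\,nM^3\kappa^{-2}\,\E(8/9)^{(N-1)/4}.
\]
Since $N$ is binomial with parameters $\lfloor(n-1)/L\rfloor$ and $3(c')^L$, the expectation is exponentially small in $n$.
\hfill$\Box$

\subsection{Proof of Theorem \ref{tails1d}}

We use the constants of Section \ref{large}, with $E_0$ from Lemma \ref{boot}. Only part (2) remains to be proved.

Fix $j_0$. One of the two halves at $j_0$ contains at least $\tau/2$ of the rich decorations. Call it free, and condition on the other half. Apply Proposition \ref{remling}(2), with $\kappa=1/4$, to any finite set of resonant configurations with waist $j_0$. This set is covered by at most $576M^3$ events of the form
\[
\Omega_z=\big\{\max(|G_j(z)|,|G_{j+1}(z)|)\ge1\text{ for all }j\big\},
\]
where $z\in\C^+$ is not random and $|z|>E_0$. There are only countably many configurations, and there are $n$ choices of $j_0$. So it suffices to show that
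\begin{equation}\label{fixed}
\PP(\Omega_z)\le Ce^{\sigma n}\vartheta^\tau .
\end{equation}

In the free half choose $N=\lfloor\tau/(8\nu+8)\rfloor$ disjoint intervals $[j,j']$ with $D_j$ and $D_{j'}$ rich and $j'-j\ge4\nu+3$. For each of them put $u=j+2\nu+1$, and consider the events
\[
\mathcal L=\{|m_{u-1}^-|\ge1\text{ or }|S_u|>1\text{ or }|S_{u+1}|>1\},\qquad
\mathcal R=\{|m_{u+2}^+|\ge1\}.
\]
If neither occurs, \eqref{rec} gives first $|m_u^-|,|m_{u+1}^+|<1$, and then $|G_u|,|G_{u+1}|\le1/(|z|-3)<1$. So on $\Omega_z$ at least half of the events $\mathcal L$ occur, or at least half of the events $\mathcal R$ do.

The event $\mathcal L$ depends only on the decorations up to $j'$. By Lemmas \ref{block} and \ref{boot}, its probability given the decorations before $j$ is at most $\theta e^{\sigma(j'-j)}$. The same holds for $\mathcal R$, with the order reversed. Summing over the possible sets of intervals, we obtain
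\[
\PP(\Omega_z)\le2\cdot2^N\theta^{N/2}e^{\sigma n}\le2(4\beta)^{\nu N/2}e^{\sigma n}\le C(4\beta)^{\tau/32}e^{\sigma n}.
\]
By the choice of $\beta$, this is \eqref{fixed}.
\hfill$\Box$

\end{document}
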